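# Osculating spaces and boundedness of log Fano pairs of bounded index

Claude

*Autonomous unpublished manuscript*

## §1 Introduction and statement of results

To classify a class of varieties one first needs to know that it falls into finitely many families. Smooth Fano varieties of a given dimension do, but singular ones do not, and this is already visible for cones over curves. The cones over rational normal curves have quotient singularities, and no fixed multiple of the canonical divisor is Cartier on all of them. The cones over elliptic normal curves are Gorenstein, and they are not log terminal. Batyrev conjectured that boundedness is restored once both phenomena are excluded. We give a short proof of this conjecture, which is known by much heavier methods.

**1.1 Definition.** A **log pair** $(X,\Delta)$ consists of a normal variety $X$ and an effective $\mathbb Q$-divisor $\Delta$ with $K_X+\Delta$ $\mathbb Q$-Cartier. Given a resolution $\pi\colon Y\to X$, the **log pullback** of $\Delta$ is the divisor $\Gamma$ such that
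$$K_Y+\Gamma=\pi^*(K_X+\Delta).$$
The pair is **kawamata log terminal** (klt) if every log pullback has coefficients less than one. If $X$ is projective of dimension $n$, the **degree** of the pair is $d=(-(K_X+\Delta))^n$.

Other terminology is as in [KM98]. The ground field is algebraically closed of characteristic zero.

**1.2 Theorem.** *Fix positive integers $n$ and $r$. The projective klt pairs $(X,\Delta)$ of dimension $n$ for which $-r(K_X+\Delta)$ is an ample Cartier divisor form a bounded family.*

The degree remains bounded when ampleness is relaxed.

**1.3 Theorem.** *Fix positive integers $n$ and $r$. There is a constant $M$ such that $d<M$ for every projective klt pair $(X,\Delta)$ of dimension $n$ for which $-r(K_X+\Delta)$ is a nef and big Cartier divisor.*

The smooth case is due to Kollár, Miyaoka and Mori [KMM92], following work of Nadel [Nad91] and Campana in Picard number one. Nikulin treated surfaces and Borisov threefolds; see [Bor01]. McKernan announced (1.2) and (1.3) in all dimensions in the preprint [McK02]. His argument constructs covering families of log canonical centres, refines them twice, and analyses them by adjunction and inversion of adjunction.

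Hacon, McKernan and Xu proved (1.2) in [HMX14, Corollary 1.8]. There it comes at the end of a simultaneous induction on four theorems, including the ACC for log canonical thresholds, which relies on the minimal model program. It also follows from Birkar's proof of the Borisov–Alexeev–Borisov conjecture [Bir19, Bir21]. The recent volume estimates of Bie, Du and Yu [BDY26] take Birkar's theorem as an input.

Our proof uses resolution of singularities and the four standard results listed in (2.1). It needs no minimal model program, no adjunction, no cutting of log canonical centres and no induction on the dimension. Kollár's effective base point free theorem is applied at the start, to embed $X$ in some $\mathbb P^N$ by a fixed multiple of $-(K_X+\Delta)$. The problem is then to bound $N$.

Let $T_a(x)\subset\mathbb P^N$ be the $a$-th osculating space of $X$ at a general point $x$, and put
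$$k(a)=\dim_x\bigl(X\cap T_a(x)\bigr).$$
We show that this function cannot stay constant for long.

**1.4 Theorem.** *Fix positive integers $n$ and $r$. For every integer $a\ge0$ there is an integer $b\ge a$, depending only on $n$, $r$ and $a$, with the following property. If $(X,\Delta)$ is a pair as in (1.2), embedded as in (2.3), and $k(a)<n$, then $k(b)>k(a)$.*

After $n$ applications of (1.4), $X$ lies in an osculating space of bounded order, and this bounds $N$. The bound is not explicit, because (4.1) is proved by Noetherian induction.

The plan of the proof is McKernan's: fibre $X$ birationally by subvarieties from a bounded family, control singularities along them by Noetherian induction, and invoke connectedness. In particular §4 is modelled on [McK02, (6.5)], although no result of that paper is used. Differentiation with respect to a moving point comes from [Nad91] and [EKL95]. Hwang and Keum [HK03] and Nakamaye [Nak03] used it to produce fibrations; see also [CP26, §4]. The places where $k(a)$ jumps are analogues, for a single linear system, of the successive minima of Ambro and Ito [AI20]. Discrepancies are compared through a finite map to projective space in [Bir21] and [BDY26], as they are in (2.3).

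As far as we know, two points are new in this setting, and they account for the brevity of the proof. First, our subvarieties are components of small linear sections of $X$, so their boundedness is automatic. Second, one hypersurface of bounded degree controls the positive part of every log pullback of $\Delta$, and this replaces adjunction.

**Sketch of proof of (1.4).** Consider the cone $X$ over a rational normal curve of degree $l\geq5$, with $rK_X$ Cartier. For $1\le a<l$ the intersection $X\cap T_a(x)$ is the ruling through $x$, so $k(a)=1$. The rulings become the fibres of a morphism $f\colon Y\to\mathbb P^1$ once the vertex is blown up. In general, the equality $k(a)=k(2a)$ produces such a fibration, see §3.

Take hyperplanes containing $T_b(x_1)$ and $T_b(x_2)$, where $b=l-1$, each with coefficient $2/b$. The resulting pair fails to be klt along two fibres of $f$. By connectedness these fibres are joined within the non-klt locus, necessarily by the exceptional curve. That curve starts with coefficient at most $1-1/r$, and each hyperplane adds $2/b$. Hence $b\le4r$, which bounds $l$.

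What matters is that a hyperplane has bounded multiplicity along any fibre it does not contain. We prove this in general in §4, and run the connectedness argument in §5.

## §2 Standard results and the embedding

Since (1.4) is a numerical statement, the Lefschetz principle allows us to prove it over $\mathbb C$. We work over $\mathbb C$ until its proof is complete. The following results are quoted.

**2.1 Theorem.**

1. *(Kawamata–Viehweg vanishing, [KM98, §2.5].) Let $(X,\Delta)$ be a projective klt pair and $L$ a Cartier divisor with $L-(K_X+\Delta)$ nef and big. Then $H^i(X,L)=0$ for $i>0$.*
2. *(Base point freeness, [KM98, 3.3] and [Kol93, 1.1].) If moreover $L$ is nef, then $|jL|$ is free for all $j\gg0$. It is also free for $j=j_n$, where $j_n\ge2$ depends only on $n=\dim X$.*
3. *(Castelnuovo–Mumford regularity, [Laz04, 1.8.5].) Let $A$ be a free ample divisor on a projective variety. Let $\mathcal F$ be a coherent sheaf and $l$ an integer with $H^i(\mathcal F((l-i)A))=0$ for all $i>0$. Then for $j\ge l$ the sheaf $\mathcal F(jA)$ is globally generated, and $H^0(\mathcal F(jA))\otimes H^0(A)\to H^0(\mathcal F((j+1)A))$ is surjective.*
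4. *([Laz04, 9.5.13].) If $D$ is an effective $\mathbb Q$-divisor on a smooth variety $Y$ and $\operatorname{mult}_yD<1$, then $(Y,D)$ is klt near $y$.*

We need one case of the connectedness theorem of Shokurov and Kollár [Kol92, 17.4], and we recall its proof.

**2.2 Lemma.** *Let $\rho\colon W\to X$ be a birational morphism of projective varieties, with $W$ smooth and $X$ normal. Let $\Theta$ be a $\mathbb Q$-divisor on $W$ with simple normal crossings support, whose negative part is $\rho$-exceptional. If $-(K_W+\Theta)$ is nef and big, then the union of the components of $\Theta$ of coefficient at least one is connected.*

*Proof.* Write $\lfloor\Theta\rfloor=S-E$, where $S$ and $E$ are effective with no common component. The union in question is the support of $S$, and $E$ is exceptional. Since
$$E-S=K_W+\{\Theta\}-(K_W+\Theta),$$
we have $H^1(W,E-S)=0$ by (2.1.1). Thus $H^0(W,E)=\mathbb C$ surjects onto $H^0(S,\mathcal O_S(E))$. The latter contains $H^0(S,\mathcal O_S)$, so $S$ is connected. ∎

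**2.3 Lemma.** *Put $m=nj_nr$ and $e=m(n+1)-1$. Let $(X,\Delta)$ be a pair as in (1.2), and let $H=-m(K_X+\Delta)$.*

1. *The complete linear system $|H|$ defines an embedding $X\subset\mathbb P^N$.*
2. *$X$ is cut out by forms of degree $e$.*
3. *There is a hypersurface $Q\not\supset X$ of degree $e$ such that $m\Delta\le Q|_X$ and, on every resolution $\pi\colon Y\to X$, the log pullback $\Gamma$ of $\Delta$ satisfies*
$$\Gamma\le\Bigl(1-\frac1m\Bigr)\Sigma,$$
*where $\Sigma$ is the reduced divisor $\pi^{-1}(Q)$.*

*Proof.* By (2.1.2) the ample divisor $A=-j_nr(K_X+\Delta)$ is free, and $H=nA$. By (2.1.1), $H^i(X,jA)=0$ for $i>0$ and $j\ge0$. So (2.1.3) applies to $\mathcal O_X$ with $l=n$. Using it $n$ times, we see that
$$H^0(jH)\otimes H^0(H)\longrightarrow H^0((j+1)H)$$
is surjective for $j\ge1$. Hence $H$ is very ample, and every section of $jH$ is the restriction of a form of degree $j$. This gives (1).

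It also gives $H^1(\mathcal I_X(n))=0$. For $2\le i\le N$, the group $H^i(\mathcal I_X(n+1-i))$ lies between $H^{i-1}(\mathcal O_X(n+1-i))$ and $H^i(\mathcal O_{\mathbb P^N}(n+1-i))$ in an exact sequence, and both of these vanish. As $e\ge n+1$, the sheaf $\mathcal I_X(e)$ is globally generated by (2.1.3). This gives (2).

Let $p\colon X\to\mathbb P^n$ be a finite linear projection. Choose canonical divisors by pulling back a rational $n$-form from $\mathbb P^n$, and set
$$G=K_X+\Delta-p^*K_{\mathbb P^n}=\operatorname{Ram}(p)+\Delta\ \ge\ \Delta,$$
where $\operatorname{Ram}$ denotes the ramification divisor. Then $mG$ is an effective Cartier divisor linearly equivalent to $-H+m(n+1)H=eH$. So $mG=Q|_X$ for a hypersurface $Q$ of degree $e$. On any resolution,
$$\Gamma=\pi^*G-\operatorname{Ram}(p\circ\pi)\le\pi^*G.$$
Thus the positive part of $\Gamma$ is supported on $\Sigma$. The coefficients of $\Gamma$ are less than one and $m\Gamma$ is integral, so (3) follows. ∎

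## §3 Fibrations by osculating spaces

In this section $X\subset\mathbb P^N$ is any projective variety of dimension $n$.

**3.1 Definition.** Near a smooth point $x$ of $X$, choose local coordinates and a holomorphic lift $u$ of the inclusion to $\mathbb C^{N+1}\setminus\{0\}$. The **osculating space** $T_a(x)\subset\mathbb P^N$ is the linear subspace spanned by the derivatives $\partial^\alpha u(x)$ with $|\alpha|\le a$. We write $k(a)$ for the dimension at $x$ of $X\cap T_a(x)$, where $x$ is general.

A hyperplane contains $T_a(x)$ precisely when its equation vanishes on $X$ to order greater than $a$ at $x$. Clearly
$$\dim T_a(x)<\binom{n+a}{n}.$$
The function $k$ is non-decreasing, and $k(a)=n$ if and only if $X\subset T_a(x)$ for general $x$.

Fix $a$, and let $U$ be a dense open subset of the smooth locus on which $T_a(x)$ and $T_{2a}(x)$ have constant dimension. For $j=a$ and $j=2a$ consider the closed subset
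$$Z_j=\{(x,y)\in U\times U\mid y\in T_j(x)\}.$$
For general $x$, every component of $Z_j$ through $(x,x)$ contains the diagonal. Therefore $n+k(j)$ is the largest dimension of a component of $Z_j$ containing the diagonal.

**3.2 Lemma.** *Let $R\subset Z_a$ be an irreducible closed subset containing the diagonal. Then $T_a(y)\subset T_{2a}(x)$ for every $(x,y)\in R$.*

*Proof.* The condition is closed, so it suffices to check it at a general point $(x_0,y_0)$ of $R$. The second projection $R\to U$ is dominant. By generic smoothness it has a local holomorphic section $y\mapsto(x(y),y)$ through this point.

Choose coordinates and lifts $u$ near $x_0$ and $v$ near $y_0$. Since $y\in T_a(x(y))$ and $T_a$ has constant dimension, there are holomorphic functions $c_\alpha$ with
$$v(y)=\sum_{|\alpha|\le a}c_\alpha(y)\,(\partial^\alpha u)(x(y)).$$
Differentiate at most $a$ times with respect to $y$. By the chain rule, the result is a linear combination of the vectors $(\partial^\beta u)(x(y))$ with $|\beta|\le2a$. ∎

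**3.3 Lemma.** *Suppose that $k(a)=k(2a)=k$. After shrinking $U$, there is a dominant morphism $\phi\colon U\to B$ to a projective variety with the following property. For every $x\in U$, the closure $F_x\subset X$ of the fibre through $x$ is an irreducible component of $X\cap T_a(x)$ of dimension $k$.*

*Proof.* Let $R$ be a component of $Z_a$ of dimension $n+k$ containing the diagonal. As $Z_a\subset Z_{2a}$ and $k(2a)=k$, it is also a component of $Z_{2a}$. Put $R_x=\{y\mid(x,y)\in R\}$.

For general $x$ the set $R_x$ has pure dimension $k$, and each of its components contains $x$. Indeed, the components of the geometric generic fibre of the first projection $R\to U$ are Galois conjugate, and the diagonal is a rational point of this fibre.

Let $(x,y)$ be a general point of $R$. Both projections are dominant, so $x$ and $y$ are general points of $U$. Moreover $R_x$ is smooth at $y$, and $Z_{2a}$ coincides with $R$ near $(x,y)$. By (3.2),
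$$R_y\subset U\cap T_a(y)\subset U\cap T_{2a}(x),$$
and the last set coincides with $R_x$ near $y$. Every component of $R_y$ passes through $y$ and has dimension $k$, so it equals the unique component of $R_x$ through $y$. Thus $R_y$ is irreducible. As $x$ is also general, $R_x$ is irreducible too, and $R_x=R_y$.

Shrink $U$, restricting $R$ accordingly, so that the closures $F_x$ of the $R_x$ form a flat family of varieties and $\dim_x(X\cap T_a(x))=k$ for all $x\in U$. Then $F_x$ is a component of $X\cap T_a(x)$. Let $\phi$ send $x$ to the point $[F_x]$ of the Hilbert scheme of $X$, and let $B$ be the closure of the image.

The equality $\phi(x)=\phi(y)$ holds at a general point of $R$, and hence on all of $R$. Conversely, $\phi(x)=\phi(y)$ implies $y\in R_y=R_x$. So the fibre of $\phi$ through $x$ is $R_x$. ∎

## §4 A bound for multiplicities along the fibres

We shall resolve the generic fibre of $\phi$, and so the next lemma is stated over an arbitrary extension of $\mathbb C$.

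**4.1 Lemma.** *Given positive integers $s$ and $e$, there is a positive integer $C$ with the following property. Let $\mathbb K\supset\mathbb C$ be a field, and let $Z$ be the zero set of some forms of degree $e$ in a projective space over $\mathbb K$ of dimension at most $s$. Let $F$ be an irreducible component of $Z$, of dimension $k$, and let $q$ be a form of degree $e$ which is not identically zero on $F$.*

*Then there are a birational morphism $g\colon F'\to F$, with $F'$ smooth and projective over $\mathbb K$, and a very ample divisor $A$ on $F'$, such that*

1. *the divisor of $g^*q$ has simple normal crossings support, and*
2. *$A^{k-1}\cdot g^*\mathcal O(1)\le C$ if $k>0$.*

*Proof.* We may fix the ambient space, say $\mathbb P^s$. The set $Z$ can be defined by $\binom{s+e}{e}$ forms, some of which may be zero. Their coefficients, together with those of $q$, give a $\mathbb K$-point of a fixed complex affine space. By Noetherian induction it suffices to show that each subvariety $V$ of this space has a dense open subset on whose $\mathbb K$-points a single constant works.

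Let $\mathcal Z\subset\mathbb P^s\times V$ be the universal zero set. Shrinking $V$, we may assume that $V$ is smooth and that all components of $\mathcal Z$ dominate it. Any $F$ as in the statement is a component of a fibre of some component $\mathcal F$ of $\mathcal Z$ on which the universal form $q$ is not identically zero. There are finitely many such $\mathcal F$, so we may fix one.

Choose a projective resolution $\mathcal F'\to\mathcal F$ on which the divisor of $q$ has simple normal crossings support. Choose a divisor $\mathcal A$ on $\mathcal F'$ which is very ample over $V$. By generic smoothness and generic flatness, we may shrink $V$ so that:

- $\mathcal F'$ and all strata of the divisor of $q$ are smooth over $V$;
- the open set on which $\mathcal F'\to\mathcal F$ is an isomorphism is dense in every fibre of $\mathcal F'$ and of $\mathcal F$.

Take for $F'$ the connected component of the fibre of $\mathcal F'$ which maps birationally to $F$, and put $A=\mathcal A|_{F'}$. Then (1) holds. The number in (2) is at most the corresponding number on the whole fibre, which is constant on $V$. ∎

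**4.2 Lemma.** *There is a positive integer $C$, depending only on $n$, $r$ and $a$, with the following property. Let $(X,\Delta)$ be embedded as in (2.3), and suppose that $k(a)=k(2a)=k$. Then there are a projective resolution $\pi\colon Y\to X$, a surjective morphism $f\colon Y\to B$ to a projective variety, and a dense open subset $B^\circ\subset B$ such that*

1. *$f$ is smooth over $B^\circ$, with irreducible fibres $Y_t$ of dimension $k$;*
2. *$\Sigma=\pi^{-1}(Q)$ has simple normal crossings on $f^{-1}(B^\circ)$;*
3. *if $t\in B^\circ$ and $D$ is a hyperplane not containing $\pi(Y_t)$, then $\operatorname{mult}_y\pi^*D\le C$ for all $y\in Y_t$.*

*Proof.* Let $C$ be given by (4.1), with $s=\binom{n+a}{n}$ and with $e$ as in (2.3). Take $\phi\colon U\to B$ from (3.3) and put $\mathbb K=\mathbb C(B)$. Let $F\subset X_{\mathbb K}$ be the closure of the generic fibre of $\phi$, and let $\Lambda\subset\mathbb P^N_{\mathbb K}$ be its linear span.

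The span of $F_x$ is contained in $T_a(x)$. So it has dimension less than $s$, and $F_x$ is a component of its intersection with $X$. Over a dense open subset of $B$ these spans are the specialisations of $\Lambda$. Hence $\dim\Lambda<s$, and $F$ is a component of $X_{\mathbb K}\cap\Lambda$. By (2.3.2) this intersection is cut out in $\Lambda$ by forms of degree $e$. Also $Q$ does not contain $F$, because $F$ dominates $X$. Thus (4.1), with $q$ the equation of $Q$, provides $g\colon F'\to F$ and $A$.

Use $A$ and $g$ to embed $F'$ in $\mathbb P^l_{\mathbb K}\times X_{\mathbb K}$ for some $l$. Take its closure in $\mathbb P^l\times X\times B$, and resolve the singularities of the closure without changing the generic fibre over $B$. This gives $Y$, $\pi$ and $f$, and $A$ extends to $Y$ as the pullback of $\mathcal O_{\mathbb P^l}(1)$.

The function field of $F'$ is $\mathbb C(X)$, so $\pi$ is birational. Since $f=\phi\circ\pi$ as rational maps, a general fibre of $f$ is birational to some $F_x$, and is in particular irreducible.

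The properties of the generic fibre $F'$ spread out over a dense open subset $B^\circ$. So we may assume that (1) and (2) hold, that $A$ is very ample on each $Y_t$, and that $A^{k-1}\cdot\pi^*H\cdot Y_t\le C$ if $k>0$. If $k=0$ then (3) is trivial, as $\pi^*D$ misses the point $Y_t$. Otherwise
$$\operatorname{mult}_y\pi^*D\le\operatorname{mult}_y\bigl(\pi^*D|_{Y_t}\bigr)\le A^{k-1}\cdot\pi^*D\cdot Y_t\le C.\qquad∎$$

## §5 Proofs of the main results

*Proof of (1.4).* Let $C$ be the constant of (4.2), and put
$$b=\max(2a,\,3nmC),\qquad c=\frac1{3mC}.$$
Suppose that $k(a)=k(b)=k<n$. Then $k(2a)=k$, so (4.2) gives $\pi\colon Y\to X$ and $f\colon Y\to B$, with $\dim B=n-k>0$.

Pick a general pair of points $(x_1,x_2)$ of $X$ and put $T_i=T_b(x_i)$. Since $k(b)<n$ and $\dim B>0$, we may assume the following:

- each $x_i$ is a smooth point of $X$, near which $\pi$ is an isomorphism;
- the points $t_i=f(\pi^{-1}(x_i))$ are distinct and lie in $B^\circ$;
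- $\dim_{x_i}(X\cap T_i)=k$, and $x_1\notin T_2$.

Choose a projective resolution $\mu\colon W\to Y$ such that $\rho=\pi\circ\mu$ factors through the blow up of $x_1$ and $x_2$, and such that the scheme-theoretic inverse image of each $T_i$ is a Cartier divisor $\Phi_i$. Let $\Gamma$ and $\Gamma_W$ be the log pullbacks of $\Delta$ to $Y$ and $W$. We may assume that the union of the supports of $\Gamma_W$, $\Phi_1$ and $\Phi_2$ has simple normal crossings. Set
$$\Theta=\Gamma_W+c\,(\Phi_1+\Phi_2).$$

Since $T_i$ is an intersection of hyperplanes, $\rho^*H-\Phi_i$ is free. As $2c<1/m$, the divisor
$$-(K_W+\Theta)\sim_{\mathbb Q}\Bigl(\frac1m-2c\Bigr)\rho^*H+c\,(\rho^*H-\Phi_1)+c\,(\rho^*H-\Phi_2)$$
is nef and big. The negative part of $\Theta$ is $\rho$-exceptional because $\Delta\ge0$. Let $S$ be the union of the components of $\Theta$ of coefficient at least one. By (2.2), its image
$$J=f(\mu(S))$$
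is a connected closed subset of $B$.

*Step 1. Both $t_1$ and $t_2$ belong to $J$.* Consider the divisor on $W$ obtained by blowing up $x_i$. Its coefficient in $\Gamma_W$ is at least $1-n$. Its coefficient in $\Phi_i$ is greater than $b$, since every hyperplane containing $T_i$ has multiplicity greater than $b$ at $x_i$. As $cb\ge n$, this divisor lies in $S$, and it maps to $t_i$.

*Step 2. If $t\in J\cap B^\circ$, then $\pi(Y_t)\subset T_1\cup T_2$.* Suppose not. Choose hyperplanes $D_i\supset T_i$ which do not contain $\pi(Y_t)$, and put
$$D=\frac1{3C}\,\pi^*(D_1+D_2).$$
By (4.2.3), $D$ has multiplicity at most $2/3$ at every point of $Y_t$. So $(Y,D)$ is klt near $Y_t$, by (2.1.4). By (4.2.2), $(Y,\Sigma)$ is log canonical near $Y_t$. Taking a convex combination, the pair
$$\Bigl(Y,\ \bigl(1-\tfrac1m\bigr)\Sigma+\tfrac1mD\Bigr)$$
is klt near $Y_t$. By (2.3.3) its boundary is at least $\Gamma+\frac1mD$, so its log pullback to $W$ is at least
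$$\Gamma_W+c\,\rho^*(D_1+D_2)\ \ge\ \Theta.$$
Hence $\mu(S)$ does not meet $Y_t$, contrary to $t\in J$.

*Step 3.* The set $J$ is connected and contains the distinct points $t_1$ and $t_2$, so it contains a curve $\Xi$ through $t_1$. By (4.2.1), $f^{-1}(\Xi\cap B^\circ)$ has pure dimension $k+1$, and it passes through $\pi^{-1}(x_1)$. By Step 2 its image in $X$ lies in $T_1\cup T_2$. Since $\pi$ is an isomorphism near $x_1$ and $x_1\notin T_2$, we obtain
$$\dim_{x_1}(X\cap T_1)\ge k+1,$$
a contradiction. ∎

*Proof of (1.2).* Embed $X$ as in (2.3). Put $a_0=0$, and let $a_{i+1}$ be the integer $b$ which (1.4) attaches to $a_i$. These integers depend only on $n$ and $r$, and $k(a_i)\ge i$ for $i\le n$. Thus $X\subset T_{a_n}(x)$ for general $x$. As $X$ spans $\mathbb P^N$,
$$N<N_0:=\binom{n+a_n}{n}.$$
Since $X$ is cut out by forms of degree $e$, Bézout's theorem gives $H^n\le e^{N_0}$. By (2.3.3) the effective integral cycle $m\Delta$ has degree at most $eH^n$. So $X$ and $m\Delta$ are cycles of bounded degree in a projective space of bounded dimension. They are therefore parametrised by finitely many Chow varieties, and the pairs $(X,\Delta)$ form a bounded family. ∎

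*Proof of (1.3).* In the ample case we have just shown that
$$d=\frac{H^n}{m^n}\le\frac{e^{N_0}}{m^n}.$$
In general, put $L=-r(K_X+\Delta)$. By (2.1.2) all large multiples of $L$ are free, and they define a birational morphism $h\colon X\to X'$ onto a normal projective variety. Two consecutive multiples of $L$ descend to $X'$, so $L\sim h^*L'$ for an ample Cartier divisor $L'$.

Put $\Delta'=h_*\Delta$. Pushing forward gives $-r(K_{X'}+\Delta')\sim L'$, and so $K_X+\Delta=h^*(K_{X'}+\Delta')$. Thus $(X',\Delta')$ is a klt pair as in (1.2), and it has the same degree as $(X,\Delta)$. ∎

## Bibliography

[AI20] F. Ambro and A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020); arXiv:1901.09341.

[BDY26] P. Bie, P. Du and Z. Yu, *Sharp polynomial upper bounds for anticanonical volumes*, arXiv:2610.10537.

[Bir19] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019), 345–463.

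[Bir21] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021), 347–405.

[Bor01] A. Borisov, *Boundedness of Fano threefolds with log-terminal singularities of given index*, J. Math. Sci. Univ. Tokyo 8 (2001), 329–342.

[CP26] J. Cao and M. Păun, *Jet estimates and canonical non-vanishing – a survey*, arXiv:2612.21064.

[EKL95] L. Ein, O. Küchle and R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995), 193–219.

[HK03] J.-M. Hwang and J. Keum, *Seshadri-exceptional foliations*, Math. Ann. 325 (2003), 287–297.

[HMX14] C. Hacon, J. McKernan and C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014), 523–571.

[KM98] J. Kollár and S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.

[KMM92] J. Kollár, Y. Miyaoka and S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992), 765–779.

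[Kol92] J. Kollár et al., *Flips and abundance for algebraic threefolds*, Astérisque 211 (1992).

[Kol93] J. Kollár, *Effective base point freeness*, Math. Ann. 296 (1993), 595–605.

[Laz04] R. Lazarsfeld, *Positivity in algebraic geometry I, II*, Springer, 2004.

[McK02] J. McKernan, *Boundedness of log terminal Fano pairs of bounded index*, arXiv:math/0205214.

[Nad91] A. Nadel, *The boundedness of degree of Fano varieties with Picard number one*, J. Amer. Math. Soc. 4 (1991), 681–692.

[Nak03] M. Nakamaye, *Seshadri constants and the geometry of surfaces*, J. Reine Angew. Math. 564 (2003), 205–214.
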